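\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcounter{scheme}
\newcommand{\scheme}[3]{\begin{center}\refstepcounter{scheme}\label{#2}%
\setlength\fboxsep{6pt}\fbox{\parbox{0.9\textwidth}{\slshape #3}}\\*[4pt]
Scheme~\thescheme: #1\end{center}}

\title{\bf Broadcast encryption with short ciphertexts\\ needs exponential keys}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a broadcast encryption scheme a center hands out keys to $n$ users. Later it
publishes a ciphertext that all users can read except for a revoked set of at
most $r$ users, who may pool their keys. The known unconditionally secure
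schemes have either ciphertexts of length nearly linear in $r$ or very long
keys. This is known to be unavoidable for combinatorial schemes, and when the
ciphertext is no longer than the message.

We show that it is unavoidable for all schemes. If $r\le n/2$ and the keys have
$k$ bits, then encrypting a single bit takes $\Omega(r/\log^2(rk))$ bits, even
if constant error and constant leakage are allowed. Thus ciphertexts of length
$r^{1-\delta}$ require keys of length $2^{\Omega(r^{\delta/2})}$. For $r=n/2$
and $k\ge n$ the bound on the ciphertext is optimal up to a factor $O(\log k)$.

The proof is an explicit attack. It remains valid when encryption and
decryption use an oracle independent of the keys, and it runs in polynomial time
when the keys are generated linearly. For linear schemes we prove a bound that
grows in proportion to the message length and is optimal up to a doubly
logarithmic factor.

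Our starting point is the symmetrization used by Csirmaz and Tardos for on-line
secret sharing on a star with isolated vertices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Broadcast encryption lets a sender address a changing audience over a channel
that everybody hears. It is used in pay television, in the protection of
recorded media, and in other settings where keys are installed once but access
rights keep changing. The notion goes back to Berkovits \cite{berkovits} and to
Fiat and Naor \cite{fiat-naor}.

A {\em center} gives a {\em key} to each of $n$ users. Later it learns a message
and a set $R$ of at most $r$ {\em revoked} users, and it publishes a
{\em ciphertext}. Each user outside $R$ is {\em privileged} and must be able to
recover the message. The members of $R$ must be unable to do so, even together.
We study {\em unconditional} security, where the revoked users have unlimited
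computing power. The two costs of a scheme are the {\em key length} $k$ of a
user and the {\em ciphertext length} $c$. The set $R$ is public and is not
counted in $c$. Unless stated otherwise the message is a single bit. Logarithms
are to base $2$, and $\Ent$ and $\Inf$ denote entropy and mutual information.

Either cost can be made small. If each subset of users has a random bit of its
own, then $c=1$ and $k=2^{n-1}$. If each user has just one private bit, then
$k=1$ and $c\le n$. The trade-off between the two has been studied since the
1990s, notably by Blundo, Frota Mattos and Stinson \cite{BMS} and by Luby and
Staddon \cite{luby-staddon}. Its most basic question is this:
\begin{quote}
Can keys of polynomial length give ciphertexts substantially shorter than the
number of revoked users, say of length $r^{0.99}$?
\end{quote}

The answer is known to be negative in two restricted situations. The first is a
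perfect scheme whose ciphertext is no longer than the message. Exponential lower
bounds on the keys at this end of the trade-off are due to Blundo and Cresti
\cite{blundo-cresti} and to Kurosawa {\em et al.} \cite{KYDB}. The second is a
combinatorial scheme, in which the users hold subsets of a pool of keys and the
message is encrypted under $c$ keys from the pool. Here the sunflower argument of
Luby and Staddon gives $c=\Omega(r/\log(rk))$ for $r\le n/2$. Related bounds are
in \cite{NNL,GRW,austrin-kreitz}. For arbitrary schemes with longer ciphertexts
we know only bounds of the product type $ck=\Omega(r)$, and these say nothing
once the keys have $r$ bits.

There is reason to be careful about extending bounds from restricted classes.
Suppose any set may be revoked, but the revoked users do not collude. This is
conditional disclosure of secrets for the index predicate. Linear schemes for it
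need $ck=\Omega(n)$, by Gay, Kerenidis and Wee \cite{GKW}. Nevertheless Liu,
Vaikuntanathan and Wee \cite{LVW} found a non-linear scheme in which both $c$ and
$k$ are $n^{o(1)}$. Also, with computational security, pairings give ciphertexts
consisting of a constant number of group elements against any coalition
\cite{BGW}.

\subsection{The connection with on-line secret sharing}

In the on-line secret sharing model of Csirmaz and Tardos \cite{csirmaz-tardos}
the dealer fixes each share when its owner arrives. Their main lower bound
concerns a star together with many isolated vertices. If the center of the star
arrives last, the dealer cannot tell leaves from isolated vertices while she is
serving them. One may therefore average over all permutations of these
participants. Conditioning on a suitable number of isolated vertices then removes
most of what the leaves have in common, and the center has to pay for each leaf
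separately.

Although \cite{csirmaz-tardos} does not discuss broadcast encryption, the
situation there is the same. The leaves are the privileged users, the isolated
vertices are the revoked users, and the share of the center is the ciphertext.
For a perfect scheme in which any set may be revoked, the proof of
\cite[Theorem~5.3]{csirmaz-tardos} gives
$$
   c\ \ge\ d-\binom d2\frac{k}{n-d+1}\qquad\text{for } 2\le d\le n .
$$
Optimizing $d$ yields the product bound $ck=\Omega(n)$.

We keep both parts of this idea: choose the users at random, and condition on
what they hold. We use it repeatedly, with the roles of $c$ and $k$ exchanged.
A random block of somewhat more than $c$ users tells, for every ciphertext at
once, how the whole population decodes it. Such a block can be used in two ways.
We can revoke it and so learn its keys. Or we can leave it privileged and forget
everything except its keys, which hardly changes how ciphertexts are decoded. By
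the chain rule the two choices split the remaining entropy between them. After
about $\log(rk)$ blocks no entropy is left, and the revoked users can manufacture
a decoder by themselves.

The tools that make the repetition work come from elsewhere. Conditionally
independent copies were brought into entropy arguments by Zhang and Yeung
\cite{zhang-yeung}. Splitting over a binary tree of sets resembles Nayak's proof
for random access codes \cite{nayak}. The union bound over ciphertexts is Occam's
razor \cite{occam}. The accumulated error is controlled by the forward and
backward martingales of Lyons and Zheng \cite{lyons-zheng}, much as in
\cite{NPSS}.

\subsection{Our contribution}

We call a scheme {\em sound} if each privileged user errs with probability at
most $1/8$, and no revoked set guesses a uniform message bit with probability
above $5/8$. Our main result answers the question above in the negative, with no
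assumption on the form of the keys, the encryption or the decryption.

\begin{theorem}\label{thm:main}
Let $1\le r\le n/2$. Every sound scheme with key length $k\ge1$ and ciphertext
length $c$ satisfies
$$
    c+1\ >\ \frac{r}{300\,(\log(rk)+7)^2}\,.
$$
Equivalently, $k>2^{\sqrt{r/(300(c+1))}}/(128\,r)$.
\end{theorem}

Two classical constructions show how close this is to the truth. Let $c^*(n,r,k)$
be the shortest ciphertext length of a sound scheme with key length at most $k$.

\begin{corollary}\label{cor:tight}
{\rm(i)} If $1\le r\le n/2$ and $\lceil\log 2n\rceil\le k\le n^{O(1)}$, then
$$
  \Omega(r/\log^2n)\ \le\ c^*(n,r,k)+1\ \le\ O(r\log n).
$$
{\rm(ii)} If $n\le k\le2^n$, then
$$
  \Omega(n/\log^2k)\ \le\ c^*(n,\lfloor n/2\rfloor,k)+1\ \le\ O(n/\log k).
$$
{\rm(iii)} For fixed $0<\delta\le1$, a sound scheme with $r\le n/2$ and
$c\le r^{1-\delta}$ has $k\ge2^{\Omega(r^{\delta/2})}$ when $r$ is large.
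\end{corollary}

The attack behind Theorem~\ref{thm:main} only draws samples from conditional
distributions of the keys and then decrypts once. So it also applies to some
computationally secure schemes.

\begin{theorem}\label{thm:oracle}
{\rm(i)} Theorem~\ref{thm:main} remains true if encryption and decryption may
use an oracle drawn independently of the keys, and security is required only
against coalitions that use the oracle for a single run of the decryption
algorithm.

\noindent
{\rm(ii)} Suppose the keys are public linear functions of a uniform vector over a
finite field. Then the attack takes time polynomial in the description of these
functions, plus the time of one decryption.
\end{theorem}

Thus if the keys are subsets of a random pool, or values of random polynomials,
then no cryptographic assumption used in encryption and decryption alone can make
the ciphertexts short.

Theorem~\ref{thm:main} applies to longer messages as well, but the bound does not
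grow with their length. For linear schemes we obtain a bound that does. Here all
lengths are counted in field elements.

\begin{theorem}\label{thm:linear}
Let $1\le r\le n/2$. Every perfect linear scheme for messages of length $\ell$
satisfies
$$
   \frac c\ell\ >\ \frac{r}{10\,J\ln(4J)}\,,\qquad\text{where }
   J=\lfloor\log(16\,rk/\ell)\rfloor+1 .
$$
\end{theorem}

For $r=\lfloor n/2\rfloor$ and $n\le k/\ell\le2^n$ this is optimal up to a factor
$O(\log\log(k/\ell))$.

\subsection{Organization}

Section~\ref{sec:def} contains the definitions, and Section~\ref{sec:upper}
recalls the two constructions used for comparison. In Section~\ref{sec:walk} we
introduce a random walk on key vectors and prove its two properties.
Section~\ref{sec:attack} turns the walk into an attack and proves
Theorem~\ref{thm:main}, Corollary~\ref{cor:tight} and Theorem~\ref{thm:oracle}.
Theorem~\ref{thm:linear} is proved in Section~\ref{sec:linear}.

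\section{Broadcast encryption schemes}\label{sec:def}

\subsection{An example}

Let $n=3$ and $r=1$, and let $x,y,z$ be independent random bits. All three users
receive $z$. In addition, the first receives $x$, the second $y$, and the third
$x\oplus y$. If nobody is revoked, the center sends the message bit masked by $z$.
To revoke the first user it sends $x$, together with the message masked by $y$.
The second user knows the mask, and the third computes it from $x$ and
$x\oplus y$. The first user learns nothing. The other two revocations are
symmetric.

Here the third user decodes by combining two parts of the ciphertext with his key.
In general a user may apply any function to the whole ciphertext, and no key
material need be common to two users.

\subsection{Formal definition}

The users are the elements of $[n]=\{1,\dots,n\}$. The keys
$K=(K_1,\dots,K_n)$ are jointly distributed random variables of finite range, with
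$\Ent(K_i)\le k$ for all $i$. For $A\subseteq[n]$ we write $K_A=(K_i)_{i\in A}$.
The message $m$ is uniform in $\{-1,1\}$ and independent of $K$.

For each $R\subseteq[n]$ with $|R|\le r$ the scheme specifies the following.
\begin{enumerate}
\item[a)] The conditional distribution of the ciphertext $w$ given $(K,m)$. The
values of $w$ lie in a set $\mathcal W$ of size at most $2^c$. Any further private
data of the center are accounted for in this distribution.
\item[b)] For each $i\notin R$, a possibly randomized decoder
$D_i^R(K_i,w)\in\{-1,1\}$. We extend it arbitrarily to all pairs of a key value
and an element of $\mathcal W$.
\end{enumerate}
The {\em advantage} of a guess $g\in\{-1,1\}$ is $\E[mg]=2\Pr[g=m]-1$. The scheme
is {\em sound} if for every $R$ each decoder has advantage at least $3/4$, while
each randomized function of $(K_R,w)$ has advantage at most $1/4$. It is
{\em perfect} if these numbers are $1$ and $0$. Only one ciphertext is ever sent.
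This makes our lower bounds stronger.

For the lower bounds we may assume that $n=2r$. Indeed, we can revoke only subsets
of the first $2r$ users and disregard the keys and decoders of all the others.

\section{Two simple schemes}\label{sec:upper}

Scheme~\ref{sch:groups} is the folklore interpolation between the two extremes
mentioned in the introduction. It works for every $r$.

\scheme{Groups of size $b$}{sch:groups}{Split the users into $\lceil n/b\rceil$
groups of size at most $b$. For every non-empty subset $T$ of a group choose an
independent random bit $x_T$, and give it to the members of $T$.

\smallskip
To revoke $R$, consider each group $G$ for which $T=G\setminus R$ is non-empty,
and send the message masked by $x_T$.}

Each privileged user knows one of the masks. The masks are independent of each
other and of $K_R$, so the scheme is perfect. It has $k\le2^{b-1}$ and
$c\le\lceil n/b\rceil$. Using vectors in $\F^\ell$ in place of bits gives a linear
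scheme with $k/\ell\le2^{b-1}$ and $c/\ell\le\lceil n/b\rceil$.

Scheme~\ref{sch:poly} is the polynomial revocation method, see
\cite{naor-pinkas}. Assume $r<n$ and put $s=\lceil\log2n\rceil$.

\scheme{Revocation by interpolation}{sch:poly}{Fix $n+r$ distinct non-zero points
of the field with $2^s$ elements: one for each user and $r$ spare points. Choose a
uniform polynomial $p$ of degree at most $r$. Each user receives the value of $p$
at his point.

\smallskip
To revoke $R$, send the values of $p$ at the points of $R$ and at the first
$r-|R|$ spare points. Also send the message masked by the first bit of $p(0)$.}

A privileged user has $r+1$ values and finds $p$. The revoked users have $r$
values, which are independent of $p(0)$. So this scheme is also perfect, with
$k=s$ and $c=rs+1$.

\section{The resampling walk}\label{sec:walk}

For $A\subseteq[n]$ and a key vector $x$ in the support of $K$, to {\em resample
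$x$ keeping $A$} means to draw $x'$ from the distribution of $K$ conditioned on
$K_A=x_A$. Let $P_A(x,x')$ be the transition probability. It is zero unless
$x_A=x'_A$, and in that case
\begin{equation}\label{eq:reversible}
  \Pr[K=x]\,P_A(x,x')=\frac{\Pr[K=x]\Pr[K=x']}{\Pr[K_A=x_A]}
  =\Pr[K=x']\,P_A(x',x).
\end{equation}
Hence resampling preserves the distribution of $K$ and is reversible. If $x$ is
distributed as $K$, then $x$ and $x'$ are conditionally independent given $x_A$.

Fix positive integers $J$ and $t$. A {\em block} is a sequence of $t$ users, with
repetitions allowed. In unions we identify a block with the set of its entries.
Take blocks $B_1,\dots,B_J$ and a string $\sigma\in\{0,1\}^J$. The blocks with
$\sigma_j=0$ are the ones to be revoked, so we put
$$
   R_j=\bigcup\,\{B_h: h\le j,\ \sigma_h=0\},\qquad R=R_J .
$$
The {\em walk} starts at $K^J=K$ and takes the following steps for
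$j=J,J-1,\dots,1$.
\begin{itemize}
\item If $\sigma_j=0$, then $K^{j-1}=K^j$.
\item If $\sigma_j=1$, then $K^{j-1}$ is obtained by resampling $K^j$ keeping
$R_{j-1}\cup B_j$.
\end{itemize}
For any fixed blocks and $\sigma$, every $K^j$ is distributed as $K$.

The first lemma says that for most $\sigma$ the end of the walk depends on the
real keys almost only through the revoked ones. For $J=1$ it is just the identity
$\Ent(K\mid K_{B_1})+\Ent(K_{B_1})=\Ent(K)$.

\begin{lemma}\label{lem:halving}
Fix the blocks, and let $a_\sigma=\Inf(K;K^0\mid K_R)$ for the walk defined by
$\sigma$. Then
$$
   \sum_{\sigma\in\{0,1\}^J}a_\sigma=\Ent(K).
$$
\end{lemma}

\begin{proof}
The set $R_j$ and the joint distribution of $(K^j,K^0)$ depend only on the first
$j$ bits of $\sigma$. So for a string $\tau$ of length $j\le J$ we can define
$$
   a_\tau=\Inf(K^j;K^0\mid K^j_{R_j}).
$$
For the empty string this is $\Ent(K)$. It therefore suffices to show that
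$a_\tau=a_{\tau0}+a_{\tau1}$ for each $\tau$ of length $j-1<J$.

Put $X=K^{j-1}$, $Y=K^0$, $A=R_{j-1}$ and $A'=A\cup B_j$. The distribution of
$(X,Y)$ is the same for $\tau0$ and for $\tau1$. By the chain rule,
\begin{equation}\label{eq:chain}
   a_\tau=\Inf(X;Y\mid X_A)=\Inf(X;Y\mid X_{A'})+\Inf(X_{A'};Y\mid X_A).
\end{equation}
If $\sigma_j=0$, then $K^j=X$ and $R_j=A'$. So the first term on the right is
$a_{\tau0}$.

If $\sigma_j=1$, then $R_j=A$. The vector $Z=K^j$ satisfies $Z_{A'}=X_{A'}$ and is
conditionally independent of $X$ given $Z_{A'}$. As $Y$ is produced from $X$ with
fresh randomness, we have $\Inf(Z;Y\mid Z_{A'})=0$. Hence
$$
   a_{\tau1}=\Inf(Z;Y\mid Z_A)=\Inf(Z_{A'};Y\mid Z_A)=\Inf(X_{A'};Y\mid X_A),
$$
which is the second term in (\ref{eq:chain}).
\end{proof}

The second lemma is where we symmetrize. It says that if the blocks kept by the
walk are random, then the walk nearly preserves averages over the users.

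\begin{lemma}\label{lem:drift}
Fix $\sigma$ and the blocks with $\sigma_j=0$. Fix functions
$f_i(x_i,v)\in[-1,1]$ of a key value $x_i$ and an element $v\in\mathcal W$, and
put
$$
   F(x,v)=\frac1n\sum_{i=1}^nf_i(x_i,v).
$$
Choose all entries of the blocks with $\sigma_j=1$ uniformly from $[n]$,
independently of each other and of $K$. Then
$$
   \E\,\max_{v\in\mathcal W}\big|F(K,v)-F(K^0,v)\big|\ \le\
   2\sqrt{\frac{2J\ln(2|\mathcal W|)}{t}}\,.
$$
\end{lemma}

\begin{proof}
Let $N=\{j:\sigma_j=1\}$. For $j\in N$, let $F_j(x,v)$ be the average of
$f_i(x_i,v)$ over the $t$ entries $i$ of $B_j$. The vectors $K^j$ and $K^{j-1}$
agree on $B_j$, so $F_j(K^j,v)=F_j(K^{j-1},v)$. For $j\notin N$ the two vectors
are equal. Telescoping gives
$$
   F(K,v)-F(K^0,v)=M_v-M'_v,
$$
where
$$
   M_v=\sum_{j\in N}(F-F_j)(K^j,v),\qquad
   M'_v=\sum_{j\in N}(F-F_j)(K^{j-1},v).
$$

The sets $R_j$ are fixed, so the transition in step $j$ involves no random block
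other than $B_j$. We can therefore generate the process in the order
$K^J,B_J,K^{J-1},B_{J-1},\dots,K^0$, where each $B_j$ with $j\in N$ is independent
of everything before it. Given the past, $(F-F_j)(K^j,v)$ is an average of $t$
independent variables, each with mean zero and values in an interval of length
$2$. By Hoeffding's lemma \cite{BLM}, its conditional moment generating function
at $\theta$ is at most $e^{\theta^2/(2t)}$. Multiplying over $j$, we get
\begin{equation}\label{eq:mgf}
   \E\,e^{\theta M_v}\le e^{J\theta^2/(2t)}\qquad\text{for all real }\theta .
\end{equation}

Now apply (\ref{eq:reversible}) to each step. For any fixed blocks, the same joint
distribution of $(K^0,\dots,K^J)$ arises if we first draw $K^0$ from the
distribution of $K$, and then obtain $K^j$ from $K^{j-1}$ by the transition of
step $j$. So we can equally well generate the process in the order
$K^0,B_1,K^1,B_2,\dots,K^J$. Again each $B_j$ with $j\in N$ is independent of
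everything before it, which now includes $K^{j-1}$. Thus (\ref{eq:mgf}) holds for
$M'_v$ too.

For $\theta>0$, Jensen's inequality and (\ref{eq:mgf}) give
$$
  \E\max_v|M_v|\le\frac1\theta\ln\sum_v\E\big(e^{\theta M_v}+e^{-\theta M_v}\big)
  \le\frac{\ln(2|\mathcal W|)}\theta+\frac{J\theta}{2t}.
$$
The minimum of the right hand side is $\sqrt{2J\ln(2|\mathcal W|)/t}$. The same
bound holds for $M'_v$, and the lemma follows by adding the two.
\end{proof}

The real ciphertext depends on the keys in a way we know nothing about. This is
why we need the maximum over all of $\mathcal W$, and it is the only place where
the ciphertext length enters.

\section{The attack}\label{sec:attack}

Let $n=2r$ and $Jt\le r$, so that $|R|\le r$ always holds. The attack is given in
Scheme~\ref{sch:attack}. The coalition obtains real keys only from the blocks with
$\sigma_j=0$. The other blocks appear only in its simulation of the walk.

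\scheme{The attack}{sch:attack}{Choose $\sigma\in\{0,1\}^J$ and the blocks
$B_1,\dots,B_J\in[n]^t$ uniformly and independently. The coalition is $R=R_J$. It
holds $K_R$ and sees the ciphertext $w$ that revokes $R$.

\smallskip
Draw $\widetilde K^J$ from the distribution of the keys conditioned on the known
value of $K_R$. Run the walk from $\widetilde K^J$, and let $\widetilde K^0$ be its
end.

\smallskip
Choose a uniform user $i\notin R$ and output $D^R_i(\widetilde K^0_i,w)$.}

\begin{theorem}\label{thm:attack}
Suppose that, for every $R$, all decoders have advantage at least $\gamma$. Then
the advantage of the attack is at least
$$
  \gamma-4\sqrt{\frac{2\ln2\cdot J(c+1)}t}-\sqrt{\frac{2\ln2\cdot\Ent(K)}{2^J}}\,.
$$
\end{theorem}

\begin{proof}
Consider first an imaginary attacker who runs the walk from the real keys $K$, and
so uses $K^0$ in place of $\widetilde K^0$.

Fix $\sigma$ and the blocks with $\sigma_j=0$. This fixes $R$. For $i\notin R$ let
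$f_i(x_i,v)$ be the expected output of $D_i^R(x_i,v)$, and for $i\in R$ let
$f_i=0$. Define $F$ as in Lemma~\ref{lem:drift}, and put $\rho=n/(n-|R|)\le2$. A
uniform privileged user who decodes $w$ with the key vector $x$ has expected
output $\rho F(x,w)$. By assumption $\rho\,\E[mF(K,w)]\ge\gamma$. Hence the
advantage of the imaginary attacker is
$$
  \rho\,\E[mF(K^0,w)]\ \ge\ \gamma-2\,\E\max_v\big|F(K,v)-F(K^0,v)\big|
  \ \ge\ \gamma-4\sqrt{\frac{2\ln2\cdot J(c+1)}t}
$$
by Lemma~\ref{lem:drift}. The same bound holds after averaging over what we fixed.

Next we compare the two attackers. Fix $\sigma$ and all the blocks. Given $K_R$,
the vector $\widetilde K^0$ is independent of $K$ and has the same conditional
distribution as $K^0$. Therefore the Kullback--Leibler divergence of the
distribution of $(K,K^0)$ from that of $(K,\widetilde K^0)$ is
$\Inf(K;K^0\mid K_R)=a_\sigma$ bits. By Pinsker's inequality \cite{BLM}, their
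total variation distance is at most $\sqrt{a_\sigma\ln2/2}$.

In both experiments the message, the ciphertext and the final guess are produced
from this pair by the same random procedure. So the two advantages differ by at
most $\sqrt{2\ln2\cdot a_\sigma}$. By Lemma~\ref{lem:halving} and the concavity of
the square root, the average of this over $\sigma$ is at most
$\sqrt{2\ln2\cdot\Ent(K)/2^J}$, whatever the blocks are.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:main})]
Assume $n=2r$, so that $\Ent(K)\le2rk$. Put $J=\lceil\log(rk)\rceil+6$ and
$t=\lfloor r/J\rfloor$. If $t=0$, then $r<J$ and there is nothing to prove.

Otherwise apply Theorem~\ref{thm:attack} with $\gamma=3/4$. Since
$\Ent(K)/2^J\le1/32$, the last term there is below $0.21$. For each choice of
$\sigma$ and the blocks, the output of the attack is a randomized function of
$(K_R,w)$. So its advantage is at most $1/4$. It follows that
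$$
   4\sqrt{\frac{2\ln2\cdot J(c+1)}t}\ \ge\ 0.29,
$$
which gives $t\le264\,J(c+1)$. Thus $r<J(t+1)\le265\,J^2(c+1)$. As
$J\le\log(rk)+7$, the theorem follows.
\end{proof}

\begin{proof}[Proof (Corollary~\ref{cor:tight})]
All lower bounds are cases of Theorem~\ref{thm:main}. The upper bound in (i) is
given by Scheme~\ref{sch:poly}. The one in (ii) is given by
Scheme~\ref{sch:groups} with $b=\lfloor\log k\rfloor$.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:oracle})]
For (i), the walk and the drawing of $\widetilde K^J$ involve only the
distribution of $K$. So the attack uses the oracle only in its final decryption.
Fix the oracle. By independence this does not change the distribution of $K$, and
the functions $f_i$ become fixed. The proof of Theorem~\ref{thm:attack} shows that
the advantage of the attack is below the average advantage of the privileged users
by at most the two error terms. These terms do not depend on the oracle. Now
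average over the oracle and conclude as for Theorem~\ref{thm:main}.

For (ii), let $K_i=\Lambda_i\xi$, where $\xi$ is uniform and the matrices
$\Lambda_i$ are public. To resample $x$ keeping $A$, choose a uniform solution
$\xi'$ of the equations $\Lambda_i\xi'=x_i$ for $i\in A$, and compute the keys
from $\xi'$. The attack does this at most $J+1$ times.
\end{proof}

The constants in the definition of soundness are not important. Suppose the
decoders have advantage exceeding that of every revoked set by $\Delta>0$. Taking
$J=\log(rk/\Delta^2)+O(1)$ in Theorem~\ref{thm:attack} gives
$c+1=\Omega\big(\Delta^2r/\log^2(2rk/\Delta)\big)$.

\section{Linear schemes and long messages}\label{sec:linear}

In a {\em linear scheme} over a finite field $\F$, the center's randomness is a
uniform vector $\xi$, and the message is an independent uniform vector in
$\F^\ell$. Each key consists of at most $k$ linear functionals of $\xi$. For each
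$R$ the ciphertext consists of at most $c$ linear functionals of $\xi$ and the
message.

Let $\Xi$ and $M$ be the spaces of all linear functionals of $\xi$ and of the
message, respectively. The key of user $i$ spans a subspace $L_i\subseteq\Xi$, and
we write $L_A=\sum_{i\in A}L_i$. The ciphertext for $R$ spans a subspace
$C\subseteq\Xi\oplus M$. The scheme is {\em perfect} if the privileged users
recover the message and the view of $R$ is independent of it. This means that
\begin{equation}\label{eq:perfect}
   M\subseteq L_i+C\quad\text{for } i\notin R,\qquad M\cap(L_R+C)=0 .
\end{equation}

We follow the plan of Section~\ref{sec:walk}, with intersections of subspaces in
place of resampling. Given blocks and $\sigma$, let $T$ be the intersection of
$L_{[n]}$ and of all $L_{B_j}$ with $\sigma_j=1$. Put
$b_\sigma=\dim\big((T+L_R)/L_R\big)$.

\begin{lemma}\label{lem:linear-halving}
For any fixed blocks, $\sum_\sigma b_\sigma\le\dim L_{[n]}$.
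\end{lemma}

\begin{proof}
Define $b_\tau$ for shorter strings in the same way, using only the first $|\tau|$
blocks. The empty string gives $\dim L_{[n]}$. Let $\tau$ have length $j-1$, with
associated space $T$ and revoked set $A$. Consider the natural surjection
$$
   (T+L_A)/L_A\ \longrightarrow\ (T+L_{A\cup B_j})/L_{A\cup B_j}.
$$
Its domain has dimension $b_\tau$ and its range has dimension $b_{\tau0}$. Its
kernel contains the image of $T\cap L_{B_j}$ modulo $L_A$, which has dimension
$b_{\tau1}$. Thus $b_{\tau0}+b_{\tau1}\le b_\tau$, and the lemma follows by
induction.
\end{proof}

The next lemma replaces Lemma~\ref{lem:drift}. The subspace $G$ in its proof is
chosen as in the Harder--Narasimhan filtration.

\begin{lemma}\label{lem:span}
Let $U_1,\dots,U_n$ be subspaces of a space $Y$ with $\dim Y\le c$. Suppose their
average dimension is at least $\ell/2$, where $0<\ell\le c$. Put
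$t=\lceil(4c/\ell)\ln(4J)\rceil$. Choose a user $i$ and at most $J$ blocks $B$ of
length $2t$, uniformly and independently. Then
$$
   \E\,\dim\Big(U_i\cap\bigcap_B\,\sum_{h\in B}U_h\Big)\ \ge\ \ell/8 .
$$
\end{lemma}

\begin{proof}
Let $\eta=\ell/(4c)$, and choose a subspace $G\subseteq Y$ maximizing
$$
   \psi(G)=\E_i\dim(U_i\cap G)-\eta\dim G .
$$
Put $V_i=U_i\cap G$. Then $\E_i\dim V_i\ge\psi(G)\ge\psi(Y)\ge\ell/4$. For each
subspace $H\subseteq G$, the inequality $\psi(G)\ge\psi(H)$ gives
\begin{equation}\label{eq:growth}
  \E_i\big[\dim(H+V_i)-\dim H\big]=\E_i\big[\dim V_i-\dim(U_i\cap H)\big]
  \ \ge\ \eta\,(\dim G-\dim H).
\end{equation}

Let $H_u$ be the sum of the spaces $V_h$ for $u$ independent uniform users $h$, and
let $g_u$ be its expected codimension in $G$. By (\ref{eq:growth}),
$g_u\le c(1-\eta)^u$. The difference $e_u=g_u-g_{u+1}$ is the expected codimension
of $V_i\cap H_u$ in $V_i$, for a further independent user $i$. So $e_u$ is
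non-increasing in $u$, and
$$
   e_{2t}\le\frac{g_t-g_{2t}}t\le\frac ct\,e^{-\eta t}\le\frac\ell4\cdot\frac1{4J}.
$$
Intersecting $V_i$ with at most $J$ independent copies of $H_{2t}$ therefore
leaves expected dimension at least $\ell/4-\ell/16\ge\ell/8$. This intersection is
contained in the space in the statement.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:linear})]
Assume $n=2r$. Fix a revoked set $R$, and let $Y$ be the projection of $C$ to
$\Xi$. Then $\dim Y\le c$. As $M\cap C=0$, there is a linear map $\phi:Y\to M$
with $C=\{y+\phi(y):y\in Y\}$. The conditions (\ref{eq:perfect}) give
$$
   \phi(L_i\cap Y)=M\quad\text{for } i\notin R,\qquad \phi(L_R\cap Y)=0 .
$$
For $i\notin R$ choose a subspace $U_i\subseteq L_i\cap Y$ that $\phi$ maps
isomorphically onto $M$. Then $\dim U_i=\ell$ and $U_i\cap L_R=0$. In particular
$c\ge\ell$ and $k\ge\ell$. For $i\in R$ put $U_i=0$. Since $|R|\le n/2$, the spaces
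$U_i$ satisfy the hypothesis of Lemma~\ref{lem:span}.

Let $J$ be as in the theorem and $t$ as in Lemma~\ref{lem:span}. Suppose that
$2tJ\le r$, and choose $J$ independent uniform blocks of length $2t$. Fix $\sigma$
and the blocks with $\sigma_j=0$. This fixes $R$ and the spaces $U_i$. Apply
Lemma~\ref{lem:span} to the remaining blocks. The space appearing there lies in
$T$ and meets $L_R$ trivially. Hence $\E\,b_\sigma\ge\ell/8$ for every $\sigma$.
Lemma~\ref{lem:linear-halving} now gives
$$
   2^J\ell/8\le\dim L_{[n]}\le2rk,
$$
contrary to the choice of $J$. So $r<2tJ$. Finally $t\le5(c/\ell)\ln(4J)$, and the
theorem follows.
\end{proof}

\section{Conclusion}

We have shown that an unconditionally secure broadcast encryption scheme cannot
combine keys of polynomial length with ciphertexts shorter than $r$ by more than a
polylogarithmic factor. The obstruction found by Luby and Staddon for
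combinatorial schemes thus holds for all schemes. The savings that non-linear
schemes achieve against a single revoked user disappear when the revoked users
collude.

Three questions are not settled here. First, for $r=n/2$ and $k\ge n$ a factor
$\log k$ remains between Theorem~\ref{thm:main} and Scheme~\ref{sch:groups}. It
comes from the accumulation of errors along the $J$ steps of the walk. We do not
know whether it can be removed.

Second, for messages of length $\ell$ we have a bound proportional to $\ell$ only
for linear schemes. The union bound in Lemma~\ref{lem:drift} is useless when the
ciphertext has more bits than there are users.

Third, Theorem~\ref{thm:oracle} requires the oracle to be independent of the keys.
It does not cover schemes in which key generation and decryption query the same
random oracle. Extending the bound to them would show that random oracles alone
cannot give broadcast encryption with short ciphertexts.

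\end{document}
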